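# Optimal polynomial meshes exist on every compact set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact set in $\mathbb C^d$ or $\mathbb R^d$ contains norming sets for polynomials of degree $n$ with $O(n^d)$ points and norming constant independent of $n$. This was known for convex bodies and some other special classes; the best general bound was $O((n\log n)^d)$. In fact $(1+\varepsilon)$ times the dimension of the polynomial space suffices. We also prove a dual interpolation theorem, and $L^p$ Marcinkiewicz–Zygmund inequalities of optimal size for arbitrary measures and all $p\ge2$. The proofs balance integrals of Vandermonde determinants of two different degrees against each other.

## 1. Introduction

Let $\mathcal P_n$ be the space of complex polynomials of degree at most $n$ on $\mathbb C^d$, and let $m_n=\binom{n+d}{d}$ be its dimension. For a nonempty set $E\subset\mathbb C^d$ put
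$$h_E(n)=\dim \mathcal P_n|_E\le m_n,\qquad \|f\|_E=\sup_E|f|.$$
A compact set $E$ has an *optimal polynomial mesh* if there are sets $Y_n\subset E$ with $|Y_n|=O(n^d)$ and a constant $C$ such that
$$\|f\|_E\le C\|f\|_{Y_n}\qquad(f\in\mathcal P_n,\ n\ge1).$$
Necessarily $|Y_n|\ge h_E(n)$. Polynomial meshes were introduced by Calvi and Levenberg [CL]. The problem of deciding which sets have optimal ones goes back to Kroó [K1].

### Previously known results

**Meshes.** For an arbitrary compact set, the best known bound is $O((n\log n)^d)$, due to Bloom, Bos, Calvi and Levenberg [BBCL, Prop. 23]. The logarithm has been removed under geometric hypotheses, notably for:

- convex polytopes and sufficiently smooth star-like domains [K1, K2], and $C^{1,1}$ domains [P];
- planar convex bodies [K3], and then all convex bodies, by Dai and Prymak [DP], confirming a conjecture of Kroó;
- uniformly perfect subsets of $\mathbb R$, by Pinasco and Venuti [PV], and quasicircles in $\mathbb C$ [Q], both in 2026.

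To my knowledge the general case was open even for compact subsets of the real line. Some algebraic structure must be used, since a general function space can require exponentially many points [KKT].

**Interpolation.** On an interval, interpolation at $(1-\varepsilon)n$ suitable nodes by polynomials of degree $n$ can be done with bounded norm. This goes back to Bernstein; see Erdős [E]. Sampling and interpolation near the critical density are also known in smooth settings, such as positive line bundles [LO] and the ball [AMO].

**Integral norms.** Dai, Kroó and Prymak [DKP] discretize the $L^p$ norm of polynomials with $O(n^d)$ points for Lebesgue measure on $C^\alpha$ domains, when $2-2/d<\alpha\le2$ and $d-1<p<\infty$. For general $m$-dimensional subspaces of $L^p$, recent work gives $O(m)$ points when $p<2$ [RR, L1] and $O(m^{p/2})$ when $p>2$ [L2]. The latter order is sharp for general subspaces. For even integers $p$, Schechtman's argument [S] gives $O((pn)^d)$ points for polynomials.

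### New results

Throughout, $C(d,\varepsilon)$ denotes a constant depending only on $d$ and $\varepsilon$.

**Theorem 1 (meshes).** *Let $E\subset\mathbb C^d$ be any nonempty compact set, $n\ge1$ and $0<\varepsilon\le1$.*

*(a) There is $Y\subset E$ such that $\|f\|_E\le(1+\varepsilon)\|f\|_Y$ for all $f\in\mathcal P_n$, and*
$$|Y|\le 4\min\big\{(25n/\varepsilon)^d,\ (8d/\varepsilon)^d\,h_E(n)\big\}.$$

*(b) If $E\subset\mathbb R^d$, then $\varepsilon$ may be replaced by $\sqrt\varepsilon$ in this bound on $|Y|$. If $E$ is the unit ball of $\mathbb R^d$ and $n\ge2$, every $Y\subset E$ with norming constant $1+\varepsilon$ has at least $(n/(11\sqrt\varepsilon))^d$ points.*

*(c) There is $Y\subset E$ with $|Y|\le(1+\varepsilon)h_E(n)$ such that $\|f\|_E\le C(d,\varepsilon)\|f\|_Y$ for all $f\in\mathcal P_n$.*

Thus every compact set has an optimal mesh. For real sets and $n\ge2$, the worst-case size is $(\Theta(n/\sqrt\varepsilon))^d$ with absolute constants.

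**Theorem 2 (interpolation).** *Let $E\subset\mathbb C^d$ be any nonempty compact set, $n\ge1$ and $0<\varepsilon<1$. There are $M\ge(1-\varepsilon)h_E(n)$ points $y_1,\dots,y_M\in E$ and polynomials $L_1,\dots,L_M\in\mathcal P_n$ such that*
$$L_i(y_j)=\delta_{ij},\qquad \sum_{i=1}^M|L_i|\le C(d,\varepsilon)\quad\text{on }E.$$

By Faber's theorem on Lebesgue constants, Theorems 1(c) and 2 fail for $\varepsilon=0$ already on $[-1,1]$.

**Theorem 3 (integral norms).** *Let $2\le p<\infty$, $n\ge1$ and $0<\varepsilon\le1$. Let $\sigma$ be any nonzero positive Borel measure on $\mathbb C^d$ with $\mathcal P_n\subset L^p(\sigma)$, and let $E=\operatorname{supp}\sigma$. There are points $y_1,\dots,y_M\in E$ and weights $\omega_j\ge0$ such that*
$$\|f\|_{L^p(\sigma)}\le\Big(\sum_{j=1}^M\omega_j|f(y_j)|^p\Big)^{1/p}\le\Lambda\|f\|_{L^p(\sigma)}\qquad(f\in\mathcal P_n).\tag{1}$$
*One can require either of the following:*

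*(a) $\Lambda=1+\varepsilon$ and $M\le C(d,\varepsilon)h_E(n)$;*

*(b) $\Lambda=C(d,\varepsilon)$ and $M\le(1+\varepsilon)h_E(n)$.*

The constants depend neither on $\sigma$ nor on $p$. All three theorems are existence results: unlike [DP], they do not describe the points geometrically.

### Method and credits

We start from the framework of Bloom and Levenberg [BL]. They study the integrals $\int|\mathrm{VDM}|^2\,d\mu\cdots d\mu$ with varying weights, using homogenization in one more variable and Zaharjuta's submultiplicativity. They also observe that the one-point marginal of such an integral is given by the diagonal of the reproducing kernel.

We treat the measure as the unknown and compare two such integrals, of degrees $k$ and $n+k$. Submultiplicativity and homogenization give a dimension inequality valid on every subset. A fixed-point argument turns it into a pointwise inequality between the two marginals (Proposition 2.3). This is the main new step, and the three theorems correspond to three choices of the varying weight.

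The passage from a comparison of kernels to a norming inequality is an idea of Bos and Vianello [BV]. Points are selected by the barrier method of Batson, Spielman and Srivastava [BSS]. Barvinok [B] combined that method with Chebyshev polynomials, as we do for Theorem 1(b). Section 6 uses a change of density in the spirit of Lewis, and trace inequalities of Berezin–Lieb type.

## 2. Balancing two Vandermonde integrals

The first lemma is a classical property of Hilbert functions, which also follows from Macaulay's theorem.

**Lemma 2.1.** *For every nonempty $S\subset\mathbb C^d$, the ratio $h_S(j)/m_j$ is nonincreasing in $j$. Hence, for $n,k\ge1$,*
$$\frac{h_S(n+k)}{h_S(k)}\le\frac{m_{n+k}}{m_k}<\Big(1+\frac nk\Big)^d.$$

*Proof.* Order the monomials by degree and then lexicographically. Call $\alpha\in\mathbb N^d$ *reducible* if $z^\alpha$ agrees on $S$ with a linear combination of earlier monomials. If $\alpha$ is reducible, so is $\alpha+\alpha'$ for every $\alpha'\in\mathbb N^d$. The irreducible monomials of degree at most $j$ form a basis of $\mathcal P_j|_S$.

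Homogenize by setting
$$\Gamma_j=\{(j-|\alpha|,\alpha):\ |\alpha|\le j,\ \alpha\text{ irreducible}\}\subset\mathbb N^{d+1}.$$
Then $|\Gamma_j|=h_S(j)$. Lowering a positive coordinate of an element of $\Gamma_{j+1}$ by one gives an element of $\Gamma_j$. Therefore
$$(j+1)|\Gamma_{j+1}|=\sum_{i=0}^d\sum_{\beta\in\Gamma_{j+1}}\beta_i\le\sum_{i=0}^d\sum_{\gamma\in\Gamma_j}(\gamma_i+1)=(j+d+1)|\Gamma_j|.$$
Since $m_{j+1}/m_j=(j+d+1)/(j+1)$, the ratio is nonincreasing. Finally, $m_{n+k}/m_k=\prod_{i=1}^d\big(1+\frac n{k+i}\big)$. ∎

For a vector $v$ in a Hilbert space, $vv^*$ denotes the operator $g\mapsto\langle g,v\rangle v$.

Let $X$ be a finite nonempty set, and let $V\subset\mathbb C^X$ be a subspace containing the constants. A weight $\mu\in(0,\infty)^X$ gives $V$ the norm $\|g\|_\mu^2=\sum_x\mu_x|g(x)|^2$. Let $k_x^V\in V$ be the reproducing kernel, so that $g(x)=\langle g,k_x^V\rangle$. Put
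$$K_V(x)=k_x^V(x)=\|k_x^V\|_\mu^2>0.$$
This depends continuously on $\mu$, and it equals $\sum_j|e_j(x)|^2$ for any orthonormal basis $(e_j)$. We have
$$|g(x)|^2\le K_V(x)\|g\|_\mu^2,\qquad \sum_x\mu_x\,k_x^V(k_x^V)^*=I_V.\tag{2}$$

**Lemma 2.2.** *(i) For every $\mu$ and every $S\subset X$,*
$$\sum_{x\in S}\mu_xK_V(x)\le\dim V|_S.$$
*(ii) For each $\eta>0$ there is $T=T(X,V,\eta)>1$ with the following property. If $\mu_x\ge T\mu_y$ for all $x\in S$ and $y\in X\setminus S$, then*
$$\sum_{x\in S}\mu_xK_V(x)\ge\dim V|_S-\eta.$$

*Proof.* Fix a basis $g_1,\dots,g_r$ of $V$, and let $g(x)$ be the column vector of its values at $x$. For an $r$-element set $J\subset X$ put $\mathrm{VDM}(J)=\det(g(x))_{x\in J}$. By the Cauchy–Binet formula,
$$Z_V(\mu):=\sum_{|J|=r}|\mathrm{VDM}(J)|^2\prod_{x\in J}\mu_x=\det G,\qquad G=\sum_x\mu_x\,g(x)g(x)^*.$$
Up to the factor $r!$, this is the Vandermonde integral of [BL]. Its terms, divided by $Z_V(\mu)$, define a probability $\mathbb P$ on the sets $J$. Then
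$$\mathbb P(x\in J)=\mu_x\frac{\partial\log Z_V}{\partial\mu_x}=\mu_x\,g(x)^*G^{-1}g(x)=\mu_xK_V(x).$$
So the sum in the lemma is the expectation of $|J\cap S|$.

If $\mathbb P(J)>0$, the vectors $g(x)$, $x\in J$, form a basis of $\mathbb C^r$. The vectors $g(x)$, $x\in S$, span a space of dimension $\dim V|_S$. Hence $|J\cap S|\le\dim V|_S$, which proves (i).

Now suppose that $\mathbb P(J)>0$ and $|J\cap S|<\dim V|_S$. Some $g(x)$ with $x\in S$ lies outside the span of $g(J\cap S)$. Its expansion in the basis $g(J)$ involves some $y\in J\setminus S$. Then $J'=(J\setminus\{y\})\cup\{x\}$ has nonzero determinant. Under the hypothesis of (ii),
$$\mathbb P(J)\le\frac{\mathbb P(J)}{\mathbb P(J')}=\frac{|\mathrm{VDM}(J)|^2}{|\mathrm{VDM}(J')|^2}\,\frac{\mu_y}{\mu_x}\le\frac CT,$$
where $C$ depends only on $X$ and $V$. There are finitely many sets $J$, so (ii) follows. ∎

From now on, whenever integers $n,k\ge1$ are given, we fix a number $c$ with
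$$m_{n+k}/m_k<c<(1+n/k)^d.\tag{3}$$

**Proposition 2.3 (balancing).** *Let $X\subset\mathbb C^d$ be finite and nonempty. Let $W=\mathcal P_k|_X$ and $U=\mathcal P_j|_X$, where $j\le n+k$. Let $\mu\mapsto\nu(\mu)$ be any continuous map of $(0,\infty)^X$ into itself. Give $W$ the weight $\mu$ and $U$ the weight $\nu=\nu(\mu)$. Then $\mu$ can be chosen so that*
$$\nu_xK_U(x)\le c\,\mu_xK_W(x)\qquad\text{for all }x\in X.\tag{4}$$

*Proof.* Put $c_0=m_{n+k}/m_k$ and $\eta=(c-c_0)/(2c)$. Take $T$ from Lemma 2.2(ii) for $W$, and let $R=|X|\log T$. For $t\in[0,R]^X$ set $\mu_x=e^{t_x}$ and
$$\Phi_x(t)=\nu_xK_U(x)-c\,\mu_xK_W(x).$$
(When $\nu=\mu$, this is the gradient of $\log(Z_U/Z_W^c)$ with respect to $t$.)

By Brouwer's theorem, the continuous self-map of $[0,R]^X$ given by
$$t\mapsto\big(\min\{R,\max\{0,t_x+\Phi_x(t)\}\}\big)_{x\in X}$$
has a fixed point $t$. At this point, $\Phi_x(t)\le0$ whenever $t_x<R$, and $\Phi_x(t)\ge0$ whenever $t_x>0$. It therefore suffices to show that no coordinate equals $R$.

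Suppose one does. The set $\{0\}\cup\{t_x:x\in X\}$ contains $0$ and $R$ and has at most $|X|+1$ elements. So it has consecutive elements $s<s'$ with $s'-s\ge\log T$. Let $S=\{x:t_x\ge s'\}$.

The set $S$ is nonempty and $\Phi_x(t)\ge0$ on $S$. Also $\mu_x\ge T\mu_y$ for $x\in S$ and $y\notin S$. Lemmas 2.2 and 2.1, together with $h_S(k)\ge1$, give
$$0\le\sum_{x\in S}\Phi_x(t)\le h_S(n+k)-c\big(h_S(k)-\eta\big)\le-(c-c_0)h_S(k)+c\eta<0.$$
This is a contradiction. ∎

## 3. Selecting points

This section contains variants of known results. Lemma 3.2 is the two-space form [BDM] of the theorem of [BSS]. Lemma 3.3 is a weighted two-space form of restricted invertibility [SS]. We include proofs because we need these exact forms over $\mathbb C$.

We use the Sherman–Morrison formula in the following form. If $A$ is Hermitian and invertible, $s\ne0$ is real, and the denominator below is nonzero, then
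$$\operatorname{tr}(A+svv^*)^{-1}=\operatorname{tr}A^{-1}-\frac{\langle A^{-2}v,v\rangle}{1/s+\langle A^{-1}v,v\rangle}.\tag{5}$$
All Hilbert spaces in this section are nonzero, and $X$ is finite.

**Lemma 3.1.** *Let $(w_x)_{x\in X}$ be vectors in a Hilbert space of dimension at most $r'$, with $\sum_x w_xw_x^*\le I$. Suppose that at each step $i=1,\dots,M$ we are given real numbers $(\lambda_x)_{x\in X}$ with $\sum_x\lambda_x\ge1$, which may depend on our earlier choices. Then we can choose at step $i$ a point $y_i$ with $\lambda_{y_i}>0$ so that, with $s_i=1/\lambda_{y_i}$,*
$$\sum_{i=1}^Ms_iw_{y_i}w_{y_i}^*\le(\sqrt M+\sqrt{r'})^2I.$$

*Proof.* Put $\beta=\sqrt{r'/M}$ and $\delta=1+\beta$. Let $B$ be the current partial sum. We maintain a number $t$ with
$$B<tI,\qquad\operatorname{tr}(t-B)^{-1}\le\beta/\delta.$$
This holds initially with $B=0$ and $t=\beta\delta M$. Each step will increase $t$ by $\delta$.

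Let $Q=(t-B)^{-1}$, $Q_1=(t+\delta-B)^{-1}$, and
$$D=\operatorname{tr}Q-\operatorname{tr}Q_1=\delta\operatorname{tr}(QQ_1)\ge\delta\operatorname{tr}Q_1^2>0.$$
The nonnegative numbers
$$\xi_x=\langle Q_1^2w_x,w_x\rangle/D+\langle Q_1w_x,w_x\rangle$$
have sum at most $1/\delta+\beta/\delta=1$. So some $y$ satisfies $\lambda_y>0$ and $\lambda_y\ge\xi_y$. Choose it, and put $B_1=B+w_yw_y^*/\lambda_y$.

If $w_y=0$, the two conditions clearly persist. Otherwise
$$\lambda_y-\langle Q_1w_y,w_y\rangle\ge\langle Q_1^2w_y,w_y\rangle/D>0.$$
Hence $B_1<(t+\delta)I$, and (5) gives $\operatorname{tr}(t+\delta-B_1)^{-1}\le\operatorname{tr}Q_1+D=\operatorname{tr}Q$. After $M$ steps, $t=M(1+\beta)^2$. ∎

**Lemma 3.2.** *Let $H,H'\subset\mathbb C^X$ be subspaces with $\dim H\le r$ and $\dim H'\le r'$. Let $M>r$ be an integer, and put*
$$\kappa=\Big(\frac{\sqrt M+\sqrt{r'}}{\sqrt M-\sqrt r}\Big)^2.$$
*There are numbers $s_x\ge0$, at most $M$ of them nonzero, such that*
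$$\sum_xs_x|g(x)|^2\ge\sum_x|g(x)|^2\quad(g\in H),\qquad\sum_xs_x|g(x)|^2\le\kappa\sum_x|g(x)|^2\quad(g\in H').$$

*Proof.* Let $u_x$ and $w_x$ be the orthogonal projections of the $x$-th coordinate vector onto $H$ and $H'$. Then $\sum u_xu_x^*=I_H$ and $\sum w_xw_x^*=I_{H'}$.

Put $\alpha=\sqrt{r/M}$ and $\delta=1-\alpha$. We run Lemma 3.1. For the current partial sum $A=\sum s_iu_{y_i}u_{y_i}^*$ we maintain a number $\ell$ with
$$A>\ell I,\qquad\operatorname{tr}(A-\ell)^{-1}\le\alpha/\delta.$$
This holds initially with $A=0$ and $\ell=-\alpha\delta M$. Each step will increase $\ell$ by $\delta$.

Let $Q=(A-\ell)^{-1}$. Since $\delta\operatorname{tr}Q<1$, we have $A>(\ell+\delta)I$. Put $Q_1=(A-\ell-\delta)^{-1}$ and $D=\operatorname{tr}Q_1-\operatorname{tr}Q=\delta\operatorname{tr}(QQ_1)>0$. Define
$$\lambda_x=\langle Q_1^2u_x,u_x\rangle/D-\langle Q_1u_x,u_x\rangle.$$
By Cauchy–Schwarz, $D^2\le\delta^2\operatorname{tr}Q\,\operatorname{tr}(QQ_1^2)\le\delta\operatorname{tr}(QQ_1^2)$. Since $Q_1^2=QQ_1+\delta QQ_1^2$, it follows that $\operatorname{tr}Q_1^2\ge D/\delta+D^2$. Therefore
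$$\sum_x\lambda_x\ge1/\delta+D-\operatorname{tr}Q_1=1/\delta-\operatorname{tr}Q\ge1.$$
For any $y$ with $\lambda_y>0$, formula (5) gives
$$\operatorname{tr}(A+u_yu_y^*/\lambda_y-\ell-\delta)^{-1}=\operatorname{tr}Q_1-D=\operatorname{tr}Q.$$
So the two conditions persist, whichever point Lemma 3.1 chooses.

After $M$ steps, $\ell=(\sqrt M-\sqrt r)^2$. Add the weights of repeated points, and divide all weights by this number. ∎

**Lemma 3.3.** *Suppose that $\sum_xu_xu_x^*=I$ in a Hilbert space of dimension $r$, and $\sum_xw_xw_x^*\le I$ in a Hilbert space of dimension at most $r$. Let $1\le M<r$. There are distinct $y_1,\dots,y_M\in X$ and numbers $s_i>0$ such that the Gram matrix of the vectors $\sqrt{s_i}\,u_{y_i}$ is at least $(\sqrt r-\sqrt M)^2I$, and*
$$\sum_is_iw_{y_i}w_{y_i}^*\le(\sqrt r+\sqrt M)^2I.$$

*Proof.* Put $\ell_0=\sqrt r(\sqrt r-\sqrt M)$ and $\delta=(\sqrt r-\sqrt M)/\sqrt M$. Then
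$$r/\ell_0-1/\delta=1,\qquad r\delta\ge\ell_0,\qquad\ell_0-M\delta=(\sqrt r-\sqrt M)^2.$$
We run Lemma 3.1 with $r'=r$. After $i$ steps, let $A=\sum_{j\le i}s_ju_{y_j}u_{y_j}^*$ and $\ell=\ell_0-i\delta$. We maintain two conditions: $A$ has exactly $i$ nonzero eigenvalues, all larger than $\ell$; and $\operatorname{tr}(A-\ell)^{-1}=-r/\ell_0$. Both hold for $i=0$.

For $i<M$ put $\ell_1=\ell-\delta>0$, $Q=(A-\ell)^{-1}$ and $Q_1=(A-\ell_1)^{-1}$. The operator $QQ_1$ is positive. Keeping only the contribution of $\ker A$, we get
$$D:=\operatorname{tr}Q-\operatorname{tr}Q_1=\delta\operatorname{tr}(QQ_1)\ge\frac{(r-i)\delta}{\ell\ell_1}.$$
On the range of $A$ we have $Q_1^2\le QQ_1$. Since $(r-i)\delta\ge\ell$,
$$\operatorname{tr}Q_1^2-D/\delta\le\frac{(r-i)\delta}{\ell\ell_1^2}\le D^2.$$
Define $\lambda_x=-\langle Q_1u_x,u_x\rangle-\langle Q_1^2u_x,u_x\rangle/D$. Then
$$\sum_x\lambda_x=r/\ell_0+D-\operatorname{tr}(Q_1^2)/D\ge r/\ell_0-1/\delta=1.$$

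Suppose $\lambda_y>0$, and let $A_1=A+u_yu_y^*/\lambda_y$. We have
$$\lambda_y+\langle Q_1u_y,u_y\rangle=-\langle Q_1^2u_y,u_y\rangle/D<0.$$
So $\det(A_1-\ell_1)$ and $\det(A-\ell_1)$ are nonzero and have opposite signs. The operator $A_1\ge A$ has rank at most $i+1$, and it has at least $i$ eigenvalues above $\ell_1$. The sign change forces exactly $i+1$ such eigenvalues. By (5), $\operatorname{tr}(A_1-\ell_1)^{-1}=\operatorname{tr}Q_1+D=\operatorname{tr}Q$. So both conditions persist.

After $M$ steps, the $M$ nonzero eigenvalues of $A$ are the eigenvalues of the Gram matrix. In particular, the points are distinct. ∎

## 4. Norming sets

We first reduce to finite sets. Given $n,k$, and $c$ as in (3), put $\theta=((1+n/k)^d/c)^{1/2}>1$. If $E$ is compact, the unit ball of $\mathcal P_{n+k}|_E$ is equicontinuous. So a sufficiently fine finite net $X\subset E$ satisfies
$$\|f\|_E\le\theta\|f\|_X\qquad(f\in\mathcal P_{n+k}).\tag{6}$$
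In particular, $h_X(j)=h_E(j)$ for $j\le n+k$. The size of $X$ will not enter any estimate.

**Proposition 4.1.** *Let $E\subset\mathbb C^d$ be nonempty and compact, $n,k\ge1$, and $r=h_E(n+k)$. For every integer $M>r$ there is $Y\subset E$ with $|Y|\le M$ and*
$$\|f\|_E\le\Big(1+\frac nk\Big)^{d/2}\,\frac{\sqrt M+\sqrt r}{\sqrt M-\sqrt r}\;\|f\|_Y\qquad(f\in\mathcal P_n).$$

*Proof.* Take $X$ as in (6), and let $W=\mathcal P_k|_X\subset U=\mathcal P_{n+k}|_X$. Proposition 2.3 with $\nu=\mu$ gives a weight $\mu$ for which $K_U\le cK_W$ on $X$.

Apply Lemma 3.2 with $H=H'=\{\sqrt\mu\,g:g\in U\}$ and $r'=r$. We obtain a set $Y\subset X$ with $|Y|\le M$, and weights $s_y$, such that
$$\|g\|_\mu^2\le\sum_{y\in Y}s_y\mu_y|g(y)|^2\le\kappa\|g\|_\mu^2\qquad(g\in U).$$
Let $f\in\mathcal P_n$ and $x\in X$, and put $g=k_x^W$. Both $g$ and $fg$ belong to $U$. By (2),
$$\begin{aligned}|f(x)|^2K_W(x)^2=|(fg)(x)|^2&\le K_U(x)\|fg\|_\mu^2\\&\le K_U(x)\|f\|_Y^2\sum_{y\in Y}s_y\mu_y|g(y)|^2\\&\le\kappa\,K_U(x)K_W(x)\|f\|_Y^2.\end{aligned}$$
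Hence $\|f\|_X\le\sqrt{c\kappa}\,\|f\|_Y$, and (6) finishes the proof. ∎

## 5. Interpolation

**Proposition 5.1.** *Let $E\subset\mathbb C^d$ be nonempty and compact, $1\le k\le n$, and $r=h_E(n)$. For every integer $1\le M<r$ there are $y_1,\dots,y_M\in E$ and $L_1,\dots,L_M\in\mathcal P_{n+k}$ with $L_i(y_j)=\delta_{ij}$ and*
$$\sum_{i=1}^M|L_i|\le\Big(1+\frac nk\Big)^{d/2}\,\frac{\sqrt r+\sqrt M}{\sqrt r-\sqrt M}\quad\text{on }E.$$

*Proof.* Take $X$ as in (6), and let $W=\mathcal P_k|_X$ and $U=\mathcal P_n|_X$. Apply Proposition 2.3 with
$$\nu_x=\mu_xK_W(x)^2.$$
Inequality (4) becomes $K_UK_W\le c$ on $X$.

By (2), Lemma 3.3 applies to $u_x=\sqrt{\nu_x}\,k_x^U$ and $w_x=\sqrt{\mu_x}\,k_x^W$. Let $y_i$ and $s_i$ be the resulting points and weights.

Let $\varphi_1,\dots,\varphi_M\in U$ be the basis dual to the vectors $\sqrt{s_i}\,u_{y_i}$ in their span. Its Gram matrix is the inverse of theirs, so it has norm at most $(\sqrt r-\sqrt M)^{-2}$. Hence
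$$\varphi_i(y_j)=\frac{\delta_{ij}}{\sqrt{s_i\nu_{y_i}}},\qquad\sum_i|\varphi_i(x)|^2=\sum_i|\langle\varphi_i,k_x^U\rangle|^2\le\frac{K_U(x)}{(\sqrt r-\sqrt M)^2}.$$
Let $\psi_i=\sqrt{s_i}\,w_{y_i}\in W$. By the choice of $\nu$ and Lemma 3.3,
$$\psi_i(y_i)=\sqrt{s_i\nu_{y_i}},\qquad\sum_i|\psi_i(x)|^2\le(\sqrt r+\sqrt M)^2K_W(x).$$

Represent $\varphi_i$ and $\psi_i$ by polynomials in $\mathcal P_n$ and $\mathcal P_k$, and put $L_i=\varphi_i\psi_i$. Then $L_i(y_j)=\delta_{ij}$. By Cauchy–Schwarz,
$$\sum_i|L_i|\le\sqrt c\;\frac{\sqrt r+\sqrt M}{\sqrt r-\sqrt M}\quad\text{on }X.$$
To pass to $E$, apply (6) to all sums $\sum_i\zeta_iL_i$ with $|\zeta_i|=1$. ∎

## 6. Integral norms

**Proposition 6.1.** *Let $p,n,\sigma,E$ be as in Theorem 3. Let $k\ge1$ and $r=h_E(n+k)$. For every integer $M>r$, inequality (1) holds for some $M$ points of $E$ and some weights, with*
$$\Lambda=\Big(1+\frac nk\Big)^d\,\frac{\sqrt M+\sqrt{2r}}{\sqrt M-\sqrt r}.$$

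*Proof.* We compare both norms in (1) with the Schatten norm of the operator of multiplication by $f$.

**Step 1: reduction to finite support.** Let $F=(1,f_2,\dots,f_h)$ be a basis of $\mathcal P_n|_E$. For $\xi\in\mathbb C^h$,
$$\int|\xi\cdot F|^p\,d\sigma=\int\Big|\xi\cdot\frac F{|F|}\Big|^p\,|F|^p\,d\sigma.$$
The measure $|F|^p\,d\sigma$ is finite. Since $E=\operatorname{supp}\sigma$, the integral has a positive minimum on $|\xi|=1$.

Partition $E$ into finitely many Borel sets $E_i$ on each of which $F/|F|$ has small oscillation. Discard the null sets. Choose $x_i\in E_i$ and give it the mass $|F(x_i)|^{-p}\int_{E_i}|F|^p\,d\sigma$. By uniform continuity, this finitely supported measure reproduces the $L^p(\sigma)$ norm on $\mathcal P_n$ up to a factor arbitrarily close to $1$.

Put $\kappa=\big((\sqrt M+\sqrt{2r})/(\sqrt M-\sqrt r)\big)^2$, and note that $c^{1-2/p}\sqrt\kappa<\Lambda$. It therefore suffices to prove (1) with the constant $c^{1-2/p}\sqrt\kappa$ when $\sigma$ is a positive weight on a finite set $X\subset E$.

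**Step 2: choice of weights.** Let $q=p/2\ge1$, $W=\mathcal P_k|_X$ and $U=\mathcal P_{n+k}|_X$. Write $a_x=\mu_xK_W(x)$ and $b_x=\nu_xK_U(x)$. Apply Proposition 2.3 with
$$\nu_x=\mu_x(\sigma_x/a_x)^{1/q}.$$
This gives $b_x\le ca_x$ for all $x$.

Apply Lemma 3.2 with $H=\sqrt\nu\,U$, $H'=\sqrt\nu\,U+\sqrt\mu\,W$ and $r'=2r$. We obtain numbers $s_x\ge0$, at most $M$ of them nonzero, such that
$$\|g\|_\nu^2\le\sum_xs_x\nu_x|g(x)|^2\le\kappa\|g\|_\nu^2\qquad(g\in U),\tag{7}$$
$$\sum_xs_x\mu_x|g(x)|^2\le\kappa\|g\|_\mu^2\qquad(g\in W).\tag{8}$$

**Step 3: trace inequalities.** Fix $f\in\mathcal P_n$, and let $T:W\to U$ be multiplication by $f$. Then $T^*k_x^U=\overline{f(x)}\,k_x^W$. Put
$$N=\operatorname{tr}(T^*T)^q=\operatorname{tr}(TT^*)^q,\qquad\tau_x=|f(x)|^2\nu_x/\mu_x,$$
$$D_s=\sum_xs_x\sigma_x|f(x)|^p=\sum_xs_xa_x\tau_x^q.$$
We claim that
$$\kappa^{1-q}N\le D_s\le\kappa c^{q-1}N.\tag{9}$$

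For the left inequality, let $(e_j)$ be an orthonormal eigenbasis of $T^*T$, and put $\pi_{jx}=s_x\mu_x|e_j(x)|^2$. Then $\sum_j\pi_{jx}=s_xa_x$, and $\sum_x\pi_{jx}\le\kappa$ by (8). By (7), $\|Te_j\|_\nu^2\le\sum_x\pi_{jx}\tau_x$. Hölder's inequality gives
$$N=\sum_j\|Te_j\|_\nu^{2q}\le\kappa^{q-1}\sum_{j,x}\pi_{jx}\tau_x^q=\kappa^{q-1}D_s.$$

For the right inequality, consider the unit vectors $v_x=k_x^U/\sqrt{K_U(x)}$. They satisfy
$$\langle TT^*v_x,v_x\rangle=|f(x)|^2K_W(x)/K_U(x)=\tau_xa_x/b_x.$$
By (7), $\sum_xs_xb_xv_xv_x^*\le\kappa I$. Using $b_x\le ca_x$ and then Jensen's inequality, we get
$$c^{1-q}D_s\le\sum_xs_xb_x(\tau_xa_x/b_x)^q\le\sum_xs_xb_x\langle(TT^*)^qv_x,v_x\rangle\le\kappa N.$$
This proves (9).

**Step 4: conclusion.** The proof of (9) used no property of $s$ and $\kappa$ other than (7) and (8). These also hold for $s\equiv1$ and $\kappa=1$. Hence
$$N\le\|f\|_{L^p(\sigma)}^p\le c^{q-1}N.$$
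Combining this with (9),
$$\|f\|_{L^p(\sigma)}^p\le(\kappa c)^{q-1}D_s\le\kappa^qc^{2q-2}\|f\|_{L^p(\sigma)}^p.$$
Set $\omega_x=(\kappa c)^{q-1}s_x\sigma_x$ and take $p$-th roots. ∎

## 7. Proofs of Theorems 1–3

Write $h=h_E(n)$.

### Theorem 1(a)

For an integer $j\ge1$, apply Proposition 4.1 with both degrees equal to $nj$ and with $M=4h_E(2nj)$. This gives a set $Y$ such that
$$\|g\|_E\le3\cdot2^{d/2}\|g\|_Y\le e^{3d/2}\|g\|_Y\qquad(g\in\mathcal P_{nj}).\tag{10}$$
By the estimate $\binom ad\le(ea/d)^d$ and Lemma 2.1,
$$|Y|\le4\min\big\{e^d(1+2nj/d)^d,\ (2j)^dh\big\}.\tag{11}$$
Take $j=\lceil3d/\varepsilon\rceil\le4d/\varepsilon$. Since $9e<25$, (11) gives the stated cardinality. Applying (10) to $g=f^j$ gives
$$\|f\|_E\le e^{\varepsilon/2}\|f\|_Y\le(1+\varepsilon)\|f\|_Y.$$

### Theorem 1(b)

Take instead $j=\lceil3d/\sqrt\varepsilon\rceil\le4d/\sqrt\varepsilon$. Again (11) gives the cardinality.

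Let $f$ have real coefficients and $\|f\|_Y\le1$. Apply (10) to $T_j\circ f$, where $T_j$ is the Chebyshev polynomial. This gives $\|T_j\circ f\|_E\le e^{3d/2}$. On the other hand, for real $t$ with $|t|\ge1+\varepsilon$,
$$|T_j(t)|\ge\tfrac12(1+\sqrt{2\varepsilon})^j\ge\tfrac12e^{0.8j\sqrt\varepsilon}\ge\tfrac12e^{2.4d}>e^{3d/2}.$$
Hence $\|f\|_E\le1+\varepsilon$. For complex $f$, apply this to $\operatorname{Re}(\zeta f)$ for all $|\zeta|=1$.

For the lower bound, let $J=2\lfloor n/2\rfloor+1\ge\max\{3,n\}$. The formula
$$g(\sin\phi)=\frac{\sin J\phi}{J\sin\phi}$$
defines an even polynomial $g$ of degree $J-1\le n$ with $g(0)=1$. We claim that
$$g(t)^2\le(1+J^2t^2/10)^{-1}\qquad(0\le t\le1).\tag{12}$$
Write $t=\sin\phi$ with $0\le\phi\le\pi/2$. If $J\phi\le\pi/2$, then
$$1-g(t)^2=\frac2{J^2}\sum_{a,b=1}^J\sin^2((a-b)\phi)\ge\frac4{3\pi^2}(J^2-1)\phi^2\ge\frac{J^2t^2}{10}.$$
Otherwise $Jt\ge J\sin(\pi/(2J))\ge3/2$, and $g(t)^2\le(Jt)^{-2}$. In both cases (12) follows.

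Let $Y$ be a subset of the unit ball with norming constant $1+\varepsilon$, and let $z$ lie in the ball. The polynomial $x\mapsto g(|x-z|/2)$ has degree at most $n$ and equals $1$ at $z$. So some $y\in Y$ satisfies
$$g(|y-z|/2)^2\ge(1+\varepsilon)^{-2}\ge(1+3\varepsilon)^{-1}.$$
By (12), $|y-z|\le11\sqrt\varepsilon/n$. The balls of this radius centred on $Y$ therefore cover the unit ball. Comparing volumes gives $|Y|\ge(n/(11\sqrt\varepsilon))^d$.

### Theorem 3(a)

Use Proposition 6.1 with $k=n\lceil4d/\varepsilon\rceil$ and $M=\lceil400/\varepsilon^2\rceil r$. Each of the two factors in $\Lambda$ is at most $e^{\varepsilon/4}$, so $\Lambda\le1+\varepsilon$. By Lemma 2.1, $r\le(6d/\varepsilon)^dh$.

### Theorems 1(c), 2 and 3(b)

First suppose that $n\ge8d/\varepsilon$ and $h\ge4/\varepsilon$. Put $k=\lfloor\varepsilon n/(8d)\rfloor$. Then $1\le k\le n/8$ and $n/k\le16d/\varepsilon$. By Lemma 2.1,
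$$h_E(n+k)\le(1+k/n)^dh\le(1+\varepsilon/4)h,$$
$$h_E(n-k)\ge(1-k/n)^dh\ge(1-\varepsilon/8)h.$$

- For Theorems 1(c) and 3(b), apply Propositions 4.1 and 6.1 with $M=\lfloor(1+\varepsilon)h\rfloor\ge(1+3\varepsilon/4)h$.
- For Theorem 2, apply Proposition 5.1 with $n-k$ in place of $n$ and with $M=\lceil(1-\varepsilon)h\rceil\le(1-3\varepsilon/4)h$.

In each case $M/r$ is bounded away from $1$ in terms of $\varepsilon$. So the resulting constant is at most $C(d,\varepsilon)$.

In the remaining cases, $h$ is bounded in terms of $d$ and $\varepsilon$. Choose $h$ Fekete points, that is, points of $E$ maximizing the modulus of the Vandermonde determinant of a basis of $\mathcal P_n|_E$. Their Lagrange polynomials have norm at most $1$ on $E$. This proves Theorems 1(c) and 2 with constant $h$.

For Theorem 3(b) in these cases, start from part (a) with $\varepsilon=1$. It gives $M\le C(d,1)h$ functionals $f\mapsto\omega_j^{1/p}f(y_j)$, which span the dual of $\mathcal P_n|_E$. Keep $h$ of them whose determinant has maximal modulus. By Cramer's rule, each of the others is a combination of these with coefficients of modulus at most $1$. So the discrete norm decreases by a factor of at most $Mh$, which is bounded in terms of $d$ and $\varepsilon$. Rescaling the weights completes the proof. ∎
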